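\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\df}{\mathsf{def}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\dtv}{d_{\mathsf{TV}}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Parallel Repetition for All Multi-Player Games:\\ A Rate Polynomial in the Answer Length}
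\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a parallel repetition theorem for all multi-player games in which, as in Raz's two-player theorem, the rate is polynomial in the gap and in the inverse of the answer length. If a game $\cG$ has at most $r$ possible query tuples and $s$-bit answers, then the probability of winning a $\val(\cG)+\eps$ fraction of $n$ parallel copies is at most
\[
\exp\Big(-\big(\tfrac{\eps}{s+2}\big)^{O(r4^r)}\cdot n\Big).
\]
Exponential decay for general games, with a constant depending on the game, was obtained only recently~\cite{Gem26,Mit26}. Our proof uses no Ramsey theory. It removes the players' answers one at a time, and reconstructs each of them from a small sample of the others.

We also show that no single polynomial works for all query distributions. For every $k\ge3$ there is a fixed $k$-player query distribution on which the rate can be as small as $s^{-\lfloor\log_2(k-2)\rfloor-2+o(1)}$. When the queries are the vectors of Hamming weight one, as in the anti-correlation game, we determine the worst-case rate: it is $s^{-2}$, up to logarithmic factors.
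\end{abstract}

\section{Introduction}

This paper studies how fast parallel repetition lowers the value of a game with many players.

In a $k$-player game $\cG$, a referee draws a query $q=(q_1,\dots,q_k)$ from a distribution $Q$ and hands $q_j$ to player $j$. Each player replies without seeing the other questions, and a fixed predicate of the query and the replies decides whether they win. The best achievable winning probability is the \textsf{value} $\val(\cG)$. In the repeated game $\cG^n$, the players receive $n$ independent queries at once and must win on all of them. The \textsf{rate} $c(\cG)$ is the largest $c$ such that $\val(\cG^n)\le e^{-cn}$ for all $n$. The \textsf{answer length} $s$ is the base-two logarithm of the number of answer tuples.

For two players, Raz~\cite{Raz98} proved that $\val(\cG)=1-\eps$ implies $c(\cG)\ge \eps^{O(1)}/s$; see also~\cite{Hol09}, and~\cite{Rao11} for a concentration bound. The form of this bound matters: the number of repetitions needed grows with the \emph{length} of an answer, and not with the number of answers. Feige and Verbitsky~\cite{FV02} showed that the factor $1/s$ is necessary, up to a logarithm.

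For three or more players, the only general result was for a long time Verbitsky's theorem that $\val(\cG^n)\to0$~\cite{Ver96}. Dinur et al.~\cite{DHVY17} singled out the GHZ game as a test case. Polynomial decay for it was proved by Holmgren and Raz~\cite{HR20}, and again by Girish, Holmgren, Mittal, Raz and Zhan~\cite{GHMRZ21}. Later work gave polynomial decay for all three-player games with binary questions~\cite{GHMRZ22,GMRZ22}, exponential decay for the GHZ game~\cite{BKM23} and for XOR games~\cite{BM26}, and stretched-exponential decay for arbitrary predicates on the GHZ queries~\cite{LLM26}. Very recently, Gemini~\cite{Gem26} proved that $c(\cG)>0$ for every game of value less than $1$; Mittal~\cite{Mit26} gives an exposition. That work also shows that, for $k\ge4$, the rate must depend on the number of questions. The natural remaining form of Raz's theorem is therefore the following.
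\begin{quote}
\emph{For a fixed number of queries, is the rate polynomial in the gap and in $1/s$?}
\end{quote}
We show that it is, even for the probability of beating the value by any margin.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that the following holds. Let $\cG$ be a game with any number of players, with answer length $s$, whose query distribution is supported on at most $r$ tuples. For all $\eps\in(0,1]$ and $n\ge1$, every strategy for $\cG^n$ wins at least $(\val(\cG)+\eps)n$ coordinates with probability at most
\[
\exp\Big(-\big(\tfrac{\eps}{s+2}\big)^{C_0\, r4^r}\cdot n\Big).
\]
In particular, if $\val(\cG)=1-\eps$ then $c(\cG)\ge(\eps/(s+2))^{C_0 r4^r}$.
\end{theorem}

The bound does not depend on the number of players or on the smallest probability of a query. For the GHZ queries it improves the concentration bound $\exp(-n^{\Omega(1)})$ of~\cite{LLM26} to $\exp(-\Omega(n))$, and it covers the non-uniform distributions left open there.

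One might hope to replace the polynomial in $1/s$ by $1/s$ itself, at the price of a constant depending on $Q$. This is false for three players, and the degree of the polynomial has to grow with the number of players.

\begin{theorem}\label{thm:lower}
Let $k\ge3$ and $h=\lfloor\log_2(k-2)\rfloor+2$. There is a $k$-player query distribution $Q$, uniform on $O(k^4)$ tuples, such that for every large $s$, some game $\cG$ with query distribution $Q$ and answer length at most $s$ satisfies
\[
\val(\cG)<1\qquad\text{and}\qquad c(\cG)\le O_k\big((\log s)^{h+1}/s^{h}\big).
\]
\end{theorem}

For one well-studied family our two arguments meet. Let $e_1,\dots,e_k\in\{0,1\}^k$ be the vectors of Hamming weight one. For $k=3$ these are the queries of the anti-correlation game~\cite{HY19}. With unbounded answers, they are the queries for which parallel repetition is equivalent to the density Hales--Jewett theorem~\cite{HHR16}.

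\begin{theorem}\label{thm:weightone}
Let $k\ge3$ and let $Q$ have support $\{e_1,\dots,e_k\}$. Every game with query distribution $Q$, answer length $s$ and value less than $1$ has rate $\Omega_Q(1/(s+1)^2)$. For every large $s$, some such game with answer length at most $s$ has rate $O_k((\log s)^3/s^2)$.
\end{theorem}

In general, the best exponent in Theorem~\ref{thm:main} lies between $\Omega(\log r)$ and $O(r4^r)$. We do not know where, nor whether it can be bounded in terms of $k$ alone. All our results concern classical strategies.

\subsection{Technical Overview}

Suppose that a strategy does too well with probability $e^{-\gamma n}$, and condition on this event. The string of queries is then within divergence $\gamma n$ of a product distribution. For small $\gamma$, we convert the repeated strategy into a one-shot strategy that beats the value.

\paragraph{Tables.}
A one-shot strategy is a table with an entry for each player $j$ and question $u$. Let $I$ be the set of queries $q$ with $q_j\ne u$. The entry $(j,u)$ is irrelevant on the queries in $I$. Moreover, player $j$ can compute his answers in the repeated game if he is shown only the symbols that lie in $I$, with all other symbols masked. We say that the entry \emph{reads} $I$. An entry that reads less is relevant to more queries. If all entries read nothing, then the repeated strategy already produces, at a typical coordinate, a table that does not depend on the query, and we are done. So we aim to make the entries read less and less.

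\paragraph{Eliminating an Entry.}
Choose a maximal set $I$ that is read by some entry, and let $u$ be that entry. Resample the masked symbols, keeping those in $I$. This leaves $u$ unchanged and produces fresh values for the other entries. For each query $g\notin I$, take $T$ such samples in which the coordinate of interest holds $g$. Then discard $u$, and use instead the value that performs best on the samples. By uniform convergence, this loses little once $T$ exceeds the length of $u$ by a large factor.

\paragraph{The Samples Read Less.}
The sampled values become new entries of the table. The main point is that they are simpler than the entry they replace. We keep only a small set of \emph{active} coordinates, and make the rest public. On the active coordinates, each sample for $g$ will be the original string with every symbol outside $I$ overwritten by $g$. Hence a sampled copy of an entry that reads $J$, where $g\notin J$, reads only $J\cap I$. This is a proper subset of $I$, so the process stops after at most $2^r$ steps.

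\paragraph{The Price is Polynomial.}
If the samples were independent, a coordinate would show the pattern just described with probability exponentially small in $T$. Instead, we let all $T$ samples for $g$ share their values on a random block containing a $1/L$ fraction of the coordinates. A constant fraction of the block then shows the pattern. The chain rule shows that sharing the block barely affects the law of the table, provided that $L$ is large compared with the length of the table. One step therefore multiplies the divergence per active coordinate by $O_r(TL)$, which is polynomial in the current lengths.

\paragraph{Lower Bounds.}
The players arrange the coordinates as the leaves of a tree, and compute iterated sums of squares along it. With inverse polynomial probability, the root takes a prescribed value. At each coordinate they reveal only the values adjacent to one root-to-leaf path. The referee's checks force a perfect one-shot strategy to report low-degree polynomials in the question. A sum of squares of polynomials is constant only if each of them is, so constancy propagates from the root down the path, where it contradicts the dependence of the leaf on the question. Each level doubles the degree, and $k$ players can check degree $k-2$.

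\subsection{Comparison to Earlier Work}

The proof in~\cite{Mit26} repeatedly clones the game, and applies the Hales--Jewett theorem once for each player--question pair, with one color per answer. Its constant is governed by iterated Hales--Jewett numbers. According to~\cite{Mit26}, the original paper~\cite{Gem26} avoids the Hales--Jewett theorem and has a better constant. We know~\cite{Gem26} only through this account, which does not state that constant, so we cannot compare with it directly. We are not aware of any earlier general bound that is polynomial in $s$.

Conditionally independent copies are also central in~\cite{HHR16,BM26,Gem26,Mit26}. The argument of~\cite{Mit26} finds copies whose answers \emph{coincide}. We never search for such a coincidence, and this is why we pay for the length of the answers and not for their number. Conditioning on success and tracking divergence comes from~\cite{Raz98,Hol09}, and revealing a random number of coordinates is in the spirit of Feige and Kilian~\cite{FK00}. Choosing a value from a small sample is the Occam argument of learning theory~\cite{BEHW87}, used in a similar way for dense constraint problems in~\cite{GGR98}. Working downward through a lattice of subsets is familiar from hypergraph regularity~\cite{Tao06}.

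Our lower bounds use Behrend's spheres~\cite{Beh46} and Rankin's iteration of them~\cite{Ran61}. Answers that name a coordinate and quote the player's input appear in~\cite{FV02,HHR16}. There the whole input is quoted, which gives a rate of about $1/s$.

\section{Notation \& Preliminaries}

All sets and random variables are finite. We write $[n]=\{1,\dots,n\}$, $X_B$ for the restriction of a string $X$ to a set $B$ of coordinates, and $\avg$ for a uniform average.

\subsection{Probability and Information}

Divergence means Kullback--Leibler divergence. Divergence, entropy and mutual information use natural logarithms. We use the chain rule and Pinsker's inequality freely~\cite{CT06}. In particular, suppose that two probability spaces are at divergence $K$, and that $(Y,X)$ is computed by the same function on both. Then the expected divergence between the two conditional laws of $X$ given $Y$ is at most $K$. Here the expectation is over the first space.

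\begin{fact}\label{fact:marginals}
Let $Y$ determine a set $B$, and let $X\in C^B$. Suppose that the expected divergence of $\law(X\mid Y)$ from the uniform distribution on $C^B$ is at most $K$. Let $\delta_i$ be the total variation distance of $\law(X_i\mid Y)$ from uniform. Then
$\E\sum_{i\in B}\delta_i\le\sqrt{K\cdot\E|B|/2}$.
\end{fact}
\begin{proof}
Subadditivity of entropy and Pinsker's inequality give $\E\sum_{i\in B}2\delta_i^2\le K$. Apply Cauchy--Schwarz.
\end{proof}

The next fact is the standard maximal form of Hoeffding's inequality.

\begin{fact}\label{fact:hoeffding}
Let $\mathcal F$ be a finite family of $[0,1]$-valued functions, and let $W_1,\dots,W_T$ be independent copies of $W$. Then
$\E\max_{f\in\mathcal F}\big|\avg_t f(W_t)-\E f(W)\big|\le\sqrt{\ln(2|\mathcal F|)/(2T)}$.
\end{fact}

\subsection{Multi-Player Games}

A $k$-player game consists of question sets $\cX_j$, answer sets $\cA_j$, a distribution $Q$ on $\prod_j\cX_j$, and a predicate $V$ on pairs of a query and an answer tuple. A strategy is a tuple of functions $\cX_j\to\cA_j$. Randomized strategies are mixtures of these, so they need no separate treatment. The answer length is $s=\sum_j\log_2|\cA_j|$. In $\cG^n$ the queries are drawn from $Q^n$, player $j$ applies a function $\cX_j^n\to\cA_j^n$, and coordinate $i$ is won if the $i$-th query and answers satisfy $V$. By definition, $c(\cG)\le-\frac1n\ln\val(\cG^n)$ for every $n$.

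\section{Tables and Schemes}

Fix a nonempty set $\Omega$ with $|\Omega|\le r$. For $I\subseteq\Omega$, let $\pi_I(q)=q$ if $q\in I$, and $\pi_I(q)=*$ otherwise. We apply $\pi_I$ to strings coordinatewise.

\begin{definition}[Table Problem]
A \textsf{table problem} $\Gamma$ consists of a nonempty set $\Sigma_I$ for each $I\subsetneq\Omega$, and a cost function $\ell_q:\Sigma\to[0,1]$ for each $q\in\Omega$, where $\Sigma=\prod_I\Sigma_I$. We require that
\begin{equation}\label{eq:local}
\ell_q(a)\text{ does not depend on }a_I\text{ whenever }q\in I.
\end{equation}
Elements $a\in\Sigma$ are \textsf{tables}. The \textsf{length} of $I$ is $s_I=\ln|\Sigma_I|$, and $I$ is \textsf{present} if $s_I>0$. We put
\[
\theta(\Gamma)=\min_{a\in\Sigma}\ \avg_{q\in\Omega}\ell_q(a).
\]
\end{definition}

\begin{definition}[Scheme]
A \textsf{scheme} $\cS$ for $\Gamma$ consists of:
\begin{itemize}
\item a \textsf{public} random variable $Z$, which determines a set $A$ of \textsf{active} coordinates;
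\item a random string $X\in\Omega^A$;
\item for each $i\in A$, a table $a^i=a^i(Z,X)$ whose entry $a^i_I$ is a function of $(Z,\pi_I(X))$, for every $I$.
\end{itemize}
Its \textsf{size} is $N=\E|A|$, which must be positive. Its \textsf{deficiency} $K$ is the expected divergence of $\law(X\mid Z)$ from the uniform distribution on $\Omega^A$. We put
\[
\df(\cS)=\frac KN,\qquad\qquad \cost(\cS)=\frac1N\,\E\sum_{i\in A}\ell_{X_i}(a^i).
\]
\end{definition}

A repeated strategy that does too well yields a scheme of small deficiency whose cost is below $\theta$.

\begin{proposition}\label{prop:start}
Let $\cG,r,s,\eps$ be as in Theorem~\ref{thm:main}. Put $p=\eps/(4r)$ and $\Omega=\{q:Q(q)\ge p\}$. Suppose that a strategy for $\cG^n$ wins at least $(\val(\cG)+\eps)n$ coordinates with probability $e^{-\gamma n}$, where $\gamma\le p^2\eps^2/8$. Then there are a table problem $\Gamma$ on $\Omega$ and a scheme $\cS$ for it with
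\[
\cost(\cS)\le\theta(\Gamma)-\frac{\eps}{3r},\qquad \df(\cS)\le\frac{2\gamma}{p}.
\]
All lengths are at most $s$, and every present set has the form $\{q\in\Omega:q_j\neq u\}$.
\end{proposition}

The proof is in Section~\ref{sec:start}. Such a scheme cannot exist if some query is read by no entry.

\begin{lemma}\label{lem:end}
If some $z\in\Omega$ lies in no present set, then every scheme satisfies
\[
\cost(\cS)\ge\theta(\Gamma)-3r\sqrt{\df(\cS)}.
\]
\end{lemma}
\begin{proof}
Let $q\neq z$ and $Y=(Z,\pi_{\Omega\setminus\{q,z\}}(X))$. The cost $\ell_q$ depends only on entries whose sets avoid both $q$ and $z$, so $\ell_q(a^i)$ is a function of $Y$. Apply Fact~\ref{fact:marginals} to the coordinates where $X_i\in\{q,z\}$. This gives
\[
\Big|\E\sum_{i\in A}\big(\one[X_i=q]-\one[X_i=z]\big)\,\ell_q(a^i)\Big|\le\sqrt{2KN}.
\]
Summing over $q$,
\[
N\cost(\cS)\ \ge\ \E\sum_{i\in A}\one[X_i=z]\sum_{q\in\Omega}\ell_q(a^i)-r\sqrt{2KN}.
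\]
The inner sum is at least $|\Omega|\,\theta(\Gamma)$. By Fact~\ref{fact:marginals} with $Y=Z$, we have $\E\sum_i\one[X_i=z]\ge N/|\Omega|-\sqrt{KN/2}$. Since $\theta(\Gamma)\le1$ and $\sqrt2+1/\sqrt2<3$, the lemma follows.
\end{proof}

\section{Key Elimination Lemma}

\begin{lemma}[Elimination]\label{lem:elim}
Let $\cS$ be a scheme for $\Gamma$, and let $I$ be a nonempty present set that is contained in no other present set. Let $0<\eta\le1/(2r)$, and put
\[
T=\Big\lceil\frac{s_I+1}{\eta^2}\Big\rceil,\qquad L=\Big\lceil\frac{\sum_Js_J}{\eta^2}\Big\rceil.
\]
If $\df(\cS)\le\eta^2/L$, then there are a table problem $\Gamma'$ on $\Omega$ and a scheme $\cS'$ for it such that
\[
\theta(\Gamma')\ge\theta(\Gamma),\qquad \cost(\cS')\le\cost(\cS)+20r\eta,\qquad \df(\cS')\le4r^{r+1}TL\cdot\df(\cS).
\]
The new lengths satisfy $s'_I=0$, $s'_J=s_J$ for $J\not\subseteq I$, and
\begin{equation}\label{eq:lengths}
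s'_J\le s_J+rT\sum_{H\supsetneq J}s_H\qquad\text{for }J\subsetneq I.
\end{equation}
\end{lemma}

This section proves the lemma. Put $C=\Omega\setminus I$, which is nonempty, and $\kappa=|C|^{-|C|}\ge r^{-r}$. We write $a[u]$ for the table $a$ with its $I$-entry replaced by $u$.

\paragraph{The New Problem.}
A table $b$ of $\Gamma'$ has two kinds of components.
\begin{itemize}
\item For each $J\neq I$, an \textsf{old component} in $\Sigma_J$. It is stored in the entry $b_J$.
\item For each $g\in C$, each $t\in[T]$, and each present $H$ with $H\not\subseteq I$ and $g\notin H$, a \textsf{sample component} $(g,t,H)$ in $\Sigma_H$. It is stored in the entry $b_{H\cap I}$.
\end{itemize}
By maximality of $I$, the set $H\cap I$ is a proper subset of $I$. It is also a proper subset of $H$. So nothing is stored in $b_I$, and the new lengths are as stated.

Given $b$ and $u\in\Sigma_I$, form a table $b^{g,t}(u)$ of $\Gamma$ as follows. Its $I$-entry is $u$. For $J\subsetneq I$, its $J$-entry is the old component. For each sample component $(g,t,H)$, its $H$-entry is that component. Each remaining entry is either not present or ignored by $\ell_g$, and we give it a fixed default value. Let $\hat u(b)$ be the first minimizer, in a fixed order on $\Sigma_I$, of
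\[
u\longmapsto\sum_{g\in C}\sum_{t\in[T]}\ell_g\big(b^{g,t}(u)\big).
\]
Let $\Dec(b)\in\Sigma$ consist of the old components of $b$, with $\hat u(b)$ as its $I$-entry. Define $\ell'_q(b)=\ell_q(\Dec(b))$. Then $\theta(\Gamma')\ge\theta(\Gamma)$.

To check~\eqref{eq:local}, let $q\in J$. The cost $\ell_q$ ignores the old component in $b_J$. The entry $b_J$ can affect $\hat u(b)$ only if $J\subsetneq I$. In that case $q\in I$, so $\ell_q$ ignores $\hat u(b)$ as well.

\paragraph{The New Scheme.}
Draw $(Z,X)$ from $\cS$. Independently, draw uniform \textsf{marks} $\mu_j\in[L]$ for $j\in A$, and a uniform $\tau\in[L]$. Define
\[
R=\{j:\mu_j<\tau\},\qquad B=\{j:\mu_j=\tau\},\qquad Y=\big(Z,\mu,\tau,\pi_I(X),X_R\big).
\]
For each $g\in C$, do the following, independently of $X$ and of the other elements of $C$, given $Y$.
\begin{enumerate}
\item Draw $\Lambda^g\in\Omega^B$ from $\law(X_B\mid Y)$.
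\item Draw $X^{g,1},\dots,X^{g,T}$ independently from $\law(X\mid Y,\ X_B=\Lambda^g)$.
\end{enumerate}
All these strings have the same image under $\pi_I$ as $X$. Let $B^*=\{j\in B:X_j\in C\}$, which is determined by $Y$. The new active set $A'\subseteq B$ is chosen by two rules:
\begin{itemize}
\item $j\in B^*$ is put in $A'$ if $\Lambda^g_j=g$ for every $g\in C$;
\item $j\in B\setminus B^*$ is put in $A'$ if an independent coin of bias $\kappa$ comes up heads.
\end{itemize}
The new string is $X'=X_{A'}$. The new public variable $Z'$ consists of $Z,\mu,\tau,A'$, and the restrictions to $A\setminus A'$ of $X$ and of all the $X^{g,t}$. The coins are not part of $Z'$.

For $i\in A'$, the new table $b^i$ has old components $a^i_J(Z,X)$ and sample components $a^i_H(Z,X^{g,t})$.

\begin{claim}\label{claim:valid}
Each entry $b^i_J$ is a function of $(Z',\pi_J(X'))$.
\end{claim}

\begin{claim}\label{claim:def}
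The new deficiency satisfies $K'\le(1+rT)K$.
\end{claim}

For $i\in B^*$, let $p_i=\law(X_i\mid Y)$, and let $\delta_i$ be its total variation distance from the uniform distribution on $C$. Since $\E|B|=N/L$, Fact~\ref{fact:marginals} and the hypothesis on $\df(\cS)$ give
\begin{equation}\label{eq:delta}
\E\sum_{i\in B^*}\delta_i\le\sqrt{\frac{KN}{2L}}\le\frac{\eta N}{L}.
\end{equation}
Given $Y$, a coordinate $i\in B^*$ becomes active with probability $\rho_i=\prod_{g\in C}p_i(g)$. The AM--GM inequality gives $\rho_i\le\kappa$. In the other direction,
\[
\frac{\rho_i}{\kappa}\ge\prod_{g\in C}\min\{1,|C|p_i(g)\}\ge1-\sum_{g\in C}\max\{0,1-|C|p_i(g)\}=1-|C|\delta_i.
\]
Together with~\eqref{eq:delta}, this bounds the new size:
\begin{equation}\label{eq:size}
N'\ge(1-r\eta)\,\frac{\kappa N}{L}.
\end{equation}

Next, the shared block has little effect on the table at a coordinate. For $i\in B$, define the following function of $(Y,X_B)$:
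\[
\Delta_i=\dtv\big(\law(a^i\mid Y,X_B),\ \law(a^i\mid Y,X_i)\big).
\]

\begin{claim}\label{claim:block}
$\E\sum_{i\in B}\Delta_i\le\eta N/L$.
\end{claim}

\begin{claim}\label{claim:cost}
$\E\sum_{i\in A'}\ell'_{X'_i}(b^i)\le\big(\cost(\cS)+8\eta\big)\,\kappa N/L$.
\end{claim}

The four claims are proved below. Claim~\ref{claim:valid} says that $\cS'$ is a scheme for $\Gamma'$. Since $r\eta\le1/2$ and $\cost(\cS)\le1$, Claim~\ref{claim:cost} and~\eqref{eq:size} give
\[
\cost(\cS')\le(\cost(\cS)+8\eta)(1+2r\eta)\le\cost(\cS)+20r\eta.
\]
Claim~\ref{claim:def} and~\eqref{eq:size} give
\[
\df(\cS')\le\frac{2(1+rT)L}{\kappa}\,\df(\cS)\le4r^{r+1}TL\cdot\df(\cS).
\]
This proves Lemma~\ref{lem:elim}. \qed

\subsection{Proof of Claim~\ref{claim:valid}}

Outside $A'$, all the strings are part of $Z'$. On $A'$ we have $X=X'$, which settles the old components. For $j\in A'$, the construction gives
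\[
X^{g,t}_j=\begin{cases}X'_j&\text{if }X'_j\in I,\\ g&\text{otherwise.}\end{cases}
\]
If $g\notin H$, it follows that $\pi_H(X^{g,t}_j)=\pi_{H\cap I}(X'_j)$. So the sample component $(g,t,H)$, which is a function of $(Z,\pi_H(X^{g,t}))$, is a function of $(Z',\pi_{H\cap I}(X'))$. \qed

\subsection{Proof of Claim~\ref{claim:def}}

We compare the real experiment with an \textsf{ideal} one. In the ideal experiment, $Z$ has the same law, $X$ is uniform on $\Omega^A$ given $Z$, and the construction is run with the conditional laws of this ideal pair. By the chain rule, $K=K_0+K_1+K_2$. The three nonnegative terms are the divergence of $Y$, the conditional divergence of $X_B$ given $Y$, and the conditional divergence of $X$ given $(Y,X_B)$. By the chain rule again, the divergence between the two entire experiments is
\[
K_0+(K_1+K_2)+|C|(K_1+TK_2)\le(1+rT)K.
\]
In the ideal experiment, given $(Z,\mu,\tau)$, the data at different coordinates are independent. For $j\in B$ and every $q\in\Omega$, we have
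\[
\Pr[j\in A'\text{ and }X_j=q]=\kappa/|\Omega|.
\]
For $q\in I$, the factor $\kappa$ comes from the coin. For $q\in C$, it comes from the $|C|$ independent uniform symbols $\Lambda^g_j\in C$. Hence, in the ideal experiment, $X'$ is uniform on $\Omega^{A'}$ given $Z'$. So $K'$ is at most the divergence between the two experiments. \qed

\subsection{Proof of Claim~\ref{claim:block}}

Fix a value of $Z$, a coordinate $i\in A$, and the marks of all the other coordinates. For $t\in[L]$, let $B_t=\{j\neq i:\mu_j=t\}$ and $R_t=B_1\cup\dots\cup B_{t-1}$. The chain rule gives
\[
\sum_{t\in[L]}\mathrm{I}\big(a^i\,;\,X_{B_t}\mid\pi_I(X),X_i,X_{R_t}\big)\le \mathrm{H}(a^i)\le\sum_Js_J\le\eta^2L.
\]
The event $\mu_i=\tau=t$ has probability $1/L^2$ and is independent of $X$. On this event, $B=B_t\cup\{i\}$ and $R=R_t$. So, by Pinsker's inequality, the conditional expectation of $\Delta_i^2$ on this event is at most the $t$-th term above. By Cauchy--Schwarz, $\E[\one[i\in B]\,\Delta_i]\le\eta/L$. Average over the other marks, sum over $i\in A$, and average over $Z$. \qed

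\subsection{Proof of Claim~\ref{claim:cost}}

Condition on $Y$. We show that the expected contribution of each $i\in B$ is at most
\begin{equation}\label{eq:contribution}
\kappa\Big(\E[\ell_{X_i}(a^i)\mid Y]+2\eta+2\E[\Delta_i\mid Y]+4\delta_i\Big),
\end{equation}
where we put $\delta_i=0$ for $i\notin B^*$. The claim then follows by summing over $i\in B$ and averaging over $Y$. Indeed, $\E\sum_{i\in B}\ell_{X_i}(a^i)=N\cost(\cS)/L$, because the marks are independent of $X$. The other three terms contribute at most $(2+2+4)\eta N/L$, by Claim~\ref{claim:block} and~\eqref{eq:delta}.

If $i\in B\setminus B^*$, then $X_i\in I$, so $\ell_{X_i}$ ignores the $I$-entry. The contribution is exactly $\kappa\E[\ell_{X_i}(a^i)\mid Y]$.

Now let $i\in B^*$. We may assume that $\rho_i>0$, since otherwise the contribution is zero. For $g\in C$ and $u\in\Sigma_I$, define
\[
\phi_g(u)=\E\big[\ell_g(a^i[u])\mid Y,\ X_i=g\big],\qquad
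\hat\phi_g(u)=\avg_{t\in[T]}\ell_g\big(a^i(Z,X^{g,t})[u]\big).
\]
The entries $a^i_J$ with $J\subseteq I$ are determined by $Y$, so they are the same for $X$ and for every $X^{g,t}$. Therefore, when $i\in A'$, the value $\hat u=\hat u(b^i)$ is the first minimizer of $\sum_g\hat\phi_g$. In particular, $\hat u$ and the event $i\in A'$ are determined by $Y$ and the samples, which are independent of $X$ given $Y$. So the contribution of $i$ equals
\begin{equation}\label{eq:exact}
\rho_i\cdot\E\Big[\sum_{g\in C}p_i(g)\,\phi_g(\hat u)\ \Big|\ Y,\ i\in A'\Big].
\end{equation}

Let $u^*=a^i_I$, which is determined by $Y$, and let $\zeta_g=\max_u|\hat\phi_g(u)-\phi_g(u)|$. By the choice of $\hat u$,
\begin{equation}\label{eq:erm}
\avg_g\phi_g(\hat u)\le\avg_g\phi_g(u^*)+2\avg_g\zeta_g.
\end{equation}
Given $Y$ and the event $i\in A'$, the block $\Lambda^g$ has law $\law(X_B\mid Y,X_i=g)$. Given also $\Lambda^g$, the value $\hat\phi_g(u)$ is an average of $T$ independent, identically distributed terms. For every $u$, their mean differs from $\phi_g(u)$ by at most $\Delta_i$, evaluated at $(Y,\Lambda^g)$. By Fact~\ref{fact:hoeffding} and the choice of $T$,
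\begin{equation}\label{eq:dev}
\E[\zeta_g\mid Y,\ i\in A']\le\eta+\E[\Delta_i\mid Y,\ X_i=g].
\end{equation}

Passing between the uniform average on $C$ and the $p_i$-average changes the mean of a $[0,1]$-valued function by at most $\delta_i$. We do this for $\phi_g(\hat u)$, for $\phi_g(u^*)$, and for $\E[\Delta_i\mid Y,X_i=g]$, the last of which carries a factor $2$. By~\eqref{eq:erm} and~\eqref{eq:dev}, the expectation in~\eqref{eq:exact} is then at most
\[
\sum_{g\in C}p_i(g)\,\phi_g(u^*)+2\eta+2\E[\Delta_i\mid Y]+4\delta_i.
\]
The first term is $\E[\ell_{X_i}(a^i)\mid Y]$. Since $\rho_i\le\kappa$, this proves~\eqref{eq:contribution}. \qed

\section{Main Proof}

We now prove Theorem~\ref{thm:main}. Put
\[
p=\frac{\eps}{4r},\qquad \eta=\frac{\eps}{200\,r^22^r},\qquad \beta=s+1+\frac{3r4^r}{\eta^2},\qquad
\gamma_0=\min\Big\{\frac{p^2\eps^2}{8},\ \frac p2\,\beta^{-5\cdot4^r}\Big\}.
\]
Since $(s+2)/\eps\ge2$, we have $\beta\le((s+2)/\eps)^{O(r)}$, and hence $\gamma_0\ge(\eps/(s+2))^{O(r4^r)}$. Suppose that some strategy wins at least $(\val(\cG)+\eps)n$ coordinates with probability at least $e^{-\gamma_0n}$. We derive a contradiction. Proposition~\ref{prop:start} gives a table problem and a scheme with
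\[
\cost\le\theta-\frac{\eps}{3r},\qquad\df\le\beta^{-5\cdot4^r}.
\]

Fix $z\in\Omega$. As long as some present set contains $z$, apply Lemma~\ref{lem:elim} to a largest such set $I$. It is contained in no other present set, because a superset would also contain $z$. A step removes $I$ and otherwise changes only the lengths of proper subsets of $I$. So no set is eliminated twice, and there are at most $2^r$ steps. We must check that the hypothesis on the deficiency holds at every step.

\begin{claim}\label{claim:params}
At every step, $T\le\beta^{2^r}$ and $L\le\beta^{2^r}$.
\end{claim}

The proof is in Section~\ref{sec:params}. Since $4r^{r+1}\le\beta^{r+1}\le\beta^{2^r}$, each step multiplies $\df$ by at most $\beta^{3\cdot2^r}$. Throughout the process, therefore,
\[
\df\le\beta^{-5\cdot4^r}\beta^{3\cdot4^r}=\beta^{-2\cdot4^r}\le\eta^2\beta^{-2^r}.
\]
So every step is permitted. At the end, $z$ lies in no present set and $\df\le\eta^2$. The quantity $\theta$ has not decreased, and the cost has grown by at most $2^r\cdot20r\eta=\eps/(10r)$. Hence the final scheme satisfies
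\[
\cost\le\theta-\frac{\eps}{3r}+\frac{\eps}{10r}<\theta-3r\eta.
\]
This contradicts Lemma~\ref{lem:end}. \qed

\subsection{Proof of Proposition~\ref{prop:start}}\label{sec:start}

The set $\Omega$ is nonempty, and its complement has $Q$-measure at most $rp=\eps/4$. Let $v=1-\val(\cG)$. The event in the hypothesis has positive probability, so $v\ge\eps$.

\paragraph{The problem.}
For each player $j$ and each $u\in\{q_j:q\in\Omega\}$, create a component $(j,u)$ with values in $\cA_j$. Store it in the entry of the set $\{q\in\Omega:q_j\neq u\}$. An entry holds at most one component of each player, so all lengths are at most $s$. Let $\ell_q(a)=Q(q)$ if the components $(j,q_j)$, $j\in[k]$, lose on $q$, and let $\ell_q(a)=0$ otherwise. Then~\eqref{eq:local} holds. Every table extends to a strategy for $\cG$, which loses with probability at least $v$. Thus
\[
\theta(\Gamma)\ge\frac{v-\eps/4}{|\Omega|}.
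\]

\paragraph{The scheme.}
Draw $\xi$ from $Q^n$ conditioned on the event in the hypothesis. Its divergence from $Q^n$ is $\gamma n$. Independently for each $i$ with $\xi_i\in\Omega$, put $i$ in $A$ with probability $p/Q(\xi_i)$. Let $Z=(A,\xi_{[n]\setminus A})$ and $X=\xi_A$.

Let the component $(j,u)$ of $a^i$ be the answer of player $j$ in coordinate $i$, when the queries are $\xi$. For $I=\{q\in\Omega:q_j\ne u\}$, the pair $(Z,\pi_I(X))$ determines the whole input of player $j$, since his question is $u$ at every masked coordinate. So this is a scheme.

If $\xi$ were drawn from $Q^n$, then $X$ would be uniform given $Z$. Hence $K\le\gamma n$. By the chain rule and Pinsker's inequality, the marginals of $\xi$ are on average within total variation distance $\sqrt{\gamma/2}\le p\eps/4$ of $Q$. Under $Q$, a coordinate is active with probability $p|\Omega|$. Therefore
\[
N\ge(1-\eps/4)\,p|\Omega|n,
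\]
which gives $\df(\cS)\le2\gamma/p$.

Given $\xi$, a lost coordinate contributes at most $(p/Q(\xi_i))\cdot Q(\xi_i)=p$ to the expected total cost, and a won coordinate contributes nothing. At most $(v-\eps)n$ coordinates are lost. So
\[
\cost(\cS)\le\frac{v-\eps}{(1-\eps/4)|\Omega|}\le\frac{v-2\eps/3}{|\Omega|}\le\theta(\Gamma)-\frac{\eps}{3r}.\tag*{\qed}
\]

\subsection{Proof of Claim~\ref{claim:params}}\label{sec:params}

Let $M_m$ be the maximum of $1$ and of all lengths $s_J$ with $|J|\ge m$ that occur during the process. Thus $M_{|\Omega|}=1$. Let $|J|=m$. The length $s_J$ starts at most $s$, and it grows only in steps with $|I|>m$. In such a step $T\le3M_{m+1}/\eta^2$, and the sum in~\eqref{eq:lengths} is at most $2^rM_{m+1}$. There are at most $2^r$ steps, so
\[
M_m\le s+\frac{3r4^r}{\eta^2}M_{m+1}^2\le\beta M_{m+1}^2.
\]
Hence $\beta M_m\le(\beta M_{m+1})^2$, and so $\beta M_0\le\beta^{2^r}$. Finally, $T\le3M_0/\eta^2\le\beta M_0$ and $L\le2^{r+1}M_0/\eta^2\le\beta M_0$. \qed

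\subsection{Proof of the First Part of Theorem~\ref{thm:weightone}}

Put $r=k$, $\eps=\min_jQ(e_j)$ and $\eta=\eps/(200k^2)$. A game of value less than $1$ has value at most $1-\eps$. Suppose that $\val(\cG^n)\ge e^{-\gamma n}$ for some $n$, where $\gamma=c_0/(s+1)^2$ and $c_0$ is sufficiently small in terms of $Q$.

Proposition~\ref{prop:start} applies, with $\Omega=\{e_1,\dots,e_k\}$. Each present set has the form $\{e_j\}$ or $\Omega\setminus\{e_j\}$. The entry of $\Omega\setminus\{e_j\}$ affects only $\ell_{e_j}$. Delete this entry, and replace $\ell_{e_j}$ by its minimum over that entry. This preserves $\theta$ and does not increase the cost.

Now all present sets are singletons. If $\{e_1\}$ is present, eliminate it by Lemma~\ref{lem:elim}. Here $T$ and $L$ are $O_Q(s+1)$. So, for small $c_0$, the step is permitted, and afterwards $\df\le O_Q(c_0)\le\eta^2$. Now $e_1$ lies in no present set, and
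\[
\cost\le\theta-\frac{\eps}{3k}+20k\eta<\theta-3k\eta.
\]
This contradicts Lemma~\ref{lem:end}. \qed

\medskip
The second part of Theorem~\ref{thm:weightone} is proved in Appendix~\ref{app:weightone}.

\section{The Exponent is Unbounded}

This section proves Theorem~\ref{thm:lower}. Put $D=2^{h-2}\le k-2$ and $M=2D+D(D+1)/2$, and let
\[
\mathcal T=\{(x,y)\in\mathbb Z^2:x\ge0,\ y\ge0,\ x+y\le M\}.
\]
The players are named $\infty,0,1,\dots,k-2$. The referee draws $(x,y)$ uniformly from $\mathcal T$. He gives $x$ to player $\infty$, and $y+jx$ to player $j$. This defines $Q$.

\paragraph{Iterated Sums of Squares.}
Let $m\ge2$, and consider the complete $m$-ary tree with leaves at level $0$ and root at level $h$. For a vector $z$ indexed by the leaves, define $\sigma_v(z)$ by the following \textsf{rule}. At a leaf, $\sigma_v(z)=z_v$. At level $1$, it is the sum of the values at the children. At higher levels, it is the sum of their squares.

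Each $\sigma_v$ is a homogeneous polynomial. Its degree $d_v$ is $1$ at a leaf, and $2^{l-1}$ at level $l\ge1$. So $d_v\le D$ at every node other than the root. On vectors of questions, all the values are nonnegative integers less than $U=(kMm)^{2^h}$. Write $d=d_v$. The polynomial $t\mapsto\sigma_v(y+tx)$ has degree at most $d$, and its coefficient of $t^d$ is $\sigma_v(x)$. Taking its $d$-th difference gives
\begin{equation}\label{eq:identity}
d!\,\sigma_v(x)=\sum_{j=0}^d(-1)^{d-j}\binom dj\,\sigma_v(y+jx).
\end{equation}

\paragraph{The Game.}
Let $R$ be a most likely value of $\sigma_{\mathrm{root}}$ on the input of player $\infty$ in $m^h$ repetitions. An answer of player $j$ names a leaf $i$. It also lists an integer $w^j_v\in[0,U)$ for each of the $hm$ nodes $v$ whose parent is an ancestor of $i$. The referee accepts if the following hold.
\begin{enumerate}
\item All players name the same leaf $i$, and $w^\infty_i=x$.
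\item $(w^\infty_v,w^0_v)\in\mathcal T$ for every listed leaf $v$.
\item For every listed node $v$, with $d=d_v$, we have $d!\,w^\infty_v=\sum_{j=0}^d(-1)^{d-j}\binom dj w^j_v$.
\item The values of player $\infty$ obey the rule at every ancestor of $i$, where the root is given the value $R$.
\end{enumerate}

\begin{claim}\label{claim:sound}
This game has value less than $1$.
\end{claim}

The proof is below. In $\cG^{m^h}$, identify the coordinates with the leaves. In coordinate $i$, each player names $i$ and lists the true values of $\sigma_v$ on his own input. By~\eqref{eq:identity}, they win every coordinate whenever $\sigma_{\mathrm{root}}$ equals $R$ on the input of player $\infty$. This has probability at least $1/U$. Hence
\[
c(\cG)\le\frac{\ln U}{m^h}=O_k\Big(\frac{\log m}{m^h}\Big).
\]
The answer length is at most $kh(\log_2m+m\log_2U)=O_k(m\log m)$. Taking $m=\Theta_k(s/\log s)$ proves Theorem~\ref{thm:lower}. \qed

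\medskip
Taking $m=k$ instead gives games in which the number of queries, the answer length and $1/(1-\val(\cG))$ are all polynomial in $k$, while $c(\cG)\le k^{-\Omega(\log k)}$. So no bound on the rate is polynomial in all of these parameters at once.

\subsection{Proof of Claim~\ref{claim:sound}}

Suppose that a strategy always wins. Since $(x,0)\in\mathcal T$ for all $0\le x\le M$, player $\infty$ always names the leaf that player $0$ names on question $0$. So every answer names the same leaf $i$. Let $F_v(x)$ be the value that player $\infty$ lists at $v$ on question $x$. Let $G_{v,j}(z)$ be the value that player $j$ lists at $v$ on question $z$.

\paragraph{The listed values are polynomials.}
Fix a listed node $v$, and put $d=d_v$ and $y=d(d+1)/2$. Let $0\le x\le2D-d-1$. For each $S\subseteq\{0,\dots,d\}$, the point $(x+|S|,\ y-\sum_{j\in S}j)$ lies in $\mathcal T$. Sum the equation of check~3 over these points, with signs $(-1)^{|S|}$. Adding $j$ to $S$ does not change the question of player $j$, so all the terms $G_{v,j}$ cancel. What remains says that the $(d+1)$-st difference of $F_v$ vanishes at $x$. Hence $F_v$ agrees on $\{0,\dots,2D\}$ with a polynomial of degree at most $d\le D$.

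\paragraph{They are constant along the path.}
Suppose that an ancestor of $i$ at level at least $2$ has a constant value on $\{0,\dots,2D\}$. By check~4, the sum of the squares of the polynomials at its children is constant on these $2D+1$ points. This sum has degree at most $2D$, so it is a constant polynomial. The leading terms of squares of real polynomials cannot cancel, so every child is constant. The root has the constant value $R$. By induction, the parent of $i$ has a constant value on $\{0,\dots,2D\}$.

\paragraph{The parent of $i$ is not constant.}
Let $v$ be a listed leaf. Check~3 reads $G_{v,1}(x+y)=F_v(x)+G_{v,0}(y)$ on $\mathcal T$. So, whenever $x+y<M$,
\[
F_v(x+1)-F_v(x)=G_{v,0}(y+1)-G_{v,0}(y).
\]
Taking $y=0$ and then $x=0$, we see that $F_v$ and $G_{v,0}$ are affine on $\{0,\dots,M\}$, with a common integer slope $\alpha_v$. Both are nonnegative. If $\alpha_v<0$, then $F_v(0)\ge M$ and $G_{v,0}(0)\ge M$, which violates check~2. So $\alpha_v\ge0$ for every listed leaf, and $\alpha_i=1$ by check~1. The value at the parent of $i$ is the sum of these $F_v$, so its slope is at least $1$. This is a contradiction. \qed

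\appendix

\section{Proof of the Second Part of Theorem~\ref{thm:weightone}}\label{app:weightone}

Arrange $m^2$ coordinates in an $m\times m$ array. The inputs of the $k$ players are then $0/1$ matrices that sum to the all-ones matrix.

An answer of player $j$ consists of a position $(a,b)\in[m]^2$, a vector $w^j\in\{0,1\}^m$ and a vector $u^j\in\{0,\dots,m\}^m$. In coordinate $(a,b)$, an honest player reports this position, row $a$ of his matrix, and the vector of all his row sums. Let $(R_1,\dots,R_k)$ be a most likely value of $(\|ku^j-m\one\|_2^2)_{j\in[k]}$ for the honest row sums. The referee accepts if the positions agree and, for every $j$,
\[
w^j_b=q_j,\qquad\sum_lw^j_l=u^j_a,\qquad\|ku^j-m\one\|_2^2=R_j,
\]
and if in addition $\sum_jw^j=\one$ and $\sum_ju^j=m\one$.

The honest players win all $m^2$ coordinates with probability at least $(k^2m^3+1)^{-k}$. So $c(\cG)=O_k((\log m)/m^2)$. The answer length is $O_k(m\log m)$, and taking $m=\Theta_k(s/\log s)$ gives the stated rate.

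It remains to rule out a perfect strategy for $\cG$. Since $k\ge3$, any two players both receive $0$ on some query. It follows that all answers of a perfect strategy name the same position $(a,b)$. Let $(w^j,u^j)$ be the answer of player $j$ to question $0$, and let $(\tilde w^j,\tilde u^j)$ be his answer to question $1$. Put
\[
f=\one-\sum_jw^j,\qquad d=m\one-\sum_ju^j.
\]
Winning on $e_j$ forces $\tilde w^j=w^j+f$ and $\tilde u^j=u^j+d$.

Both $u^j$ and $\tilde u^j$ pass the norm check, so $2\langle ku^j-m\one,d\rangle+k\|d\|_2^2=0$. Sum this over $j$, using $\sum_j(ku^j-m\one)=-kd$. We get $k(k-2)\|d\|_2^2=0$, so $d=0$.

On the other hand, every coordinate of $f$ is nonnegative. Indeed, if $f_l<0$, then $\tilde w^j_l\ge0$ forces $w^j_l=1$ for all $j$. But then $f_l=1-k\le-2$, so $\tilde w^j_l<0$, which is impossible. Also $f_b=\tilde w^j_b-w^j_b=1$. Hence $d_a=\tilde u^j_a-u^j_a=\sum_lf_l\ge1$, a contradiction. \qed

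\begin{thebibliography}{GHMRZ22}

\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem[BEHW87]{BEHW87} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~Warmuth. Occam's razor. \emph{Inform. Process. Lett.}, 24:377--380, 1987.

\bibitem[BKM23]{BKM23} M.~Braverman, S.~Khot, and D.~Minzer. Parallel repetition for the GHZ game: Exponential decay. In \emph{FOCS}, 2023.

\bibitem[BM26]{BM26} M.~Braverman and D.~Minzer. Parallel repetition for $k$-player XOR games. arXiv:2610.30455, 2026.

\bibitem[CT06]{CT06} T.~Cover and J.~Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem[DHVY17]{DHVY17} I.~Dinur, P.~Harsha, R.~Venkat, and H.~Yuen. Multiplayer parallel repetition for expanding games. In \emph{ITCS}, 2017.

\bibitem[FK00]{FK00} U.~Feige and J.~Kilian. Two-prover protocols---low error at affordable rates. \emph{SIAM J. Comput.}, 30(1):324--346, 2000.

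\bibitem[FV02]{FV02} U.~Feige and O.~Verbitsky. Error reduction by parallel repetition---a negative result. \emph{Combinatorica}, 22(4):461--478, 2002.

\bibitem[Gem26]{Gem26} Gemini. Exponential parallel repetition for all multiplayer games. Preprint, \texttt{github.com/google/gemini-math}, 2026.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 45(4):653--750, 1998.

\bibitem[GHMRZ21]{GHMRZ21} U.~Girish, J.~Holmgren, K.~Mittal, R.~Raz, and W.~Zhan. Parallel repetition for the GHZ game: A simpler proof. In \emph{APPROX/RANDOM}, 2021. arXiv:2107.06156.

\bibitem[GHMRZ22]{GHMRZ22} U.~Girish, J.~Holmgren, K.~Mittal, R.~Raz, and W.~Zhan. Parallel repetition for all 3-player games over binary alphabet. In \emph{STOC}, 2022.

\bibitem[GMRZ22]{GMRZ22} U.~Girish, K.~Mittal, R.~Raz, and W.~Zhan. Polynomial bounds on parallel repetition for all 3-player games with binary inputs. In \emph{APPROX/RANDOM}, 2022.

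\bibitem[HHR16]{HHR16} J.~H\k{a}z{\l}a, T.~Holenstein, and A.~Rao. Forbidden subgraph bounds for parallel repetition and the density Hales--Jewett theorem. arXiv:1604.05757, 2016.

\bibitem[Hol09]{Hol09} T.~Holenstein. Parallel repetition: Simplifications and the no-signaling case. \emph{Theory Comput.}, 5:141--172, 2009.

\bibitem[HR20]{HR20} J.~Holmgren and R.~Raz. A parallel repetition theorem for the GHZ game. arXiv:2008.05059, 2020.

\bibitem[HY19]{HY19} J.~Holmgren and L.~Yang. The parallel repetition of non-signaling games: Counterexamples and dichotomy. In \emph{STOC}, 2019.

\bibitem[LLM26]{LLM26} Y.~P. Liu, S.~Lovett, and K.~Mittal. Improved parallel repetition for GHZ-supported games via spreadness. In \emph{CCC}, 2026. arXiv:2602.09290.

\bibitem[Mit26]{Mit26} K.~Mittal. Exponential parallel repetition for all multiplayer games: An exposition. arXiv:2612.19512, 2026.

\bibitem[Ran61]{Ran61} R.~A. Rankin. Sets of integers containing not more than a given number of terms in arithmetical progression. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 65:332--344, 1961.

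\bibitem[Rao11]{Rao11} A.~Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM J. Comput.}, 40(6):1871--1891, 2011.

\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3):763--803, 1998.

\bibitem[Tao06]{Tao06} T.~Tao. A variant of the hypergraph removal lemma. \emph{J. Combin. Theory Ser. A}, 113(7):1257--1280, 2006.

\bibitem[Ver96]{Ver96} O.~Verbitsky. Towards the parallel repetition conjecture. \emph{Theoret. Comput. Sci.}, 157(2):277--282, 1996.

\end{thebibliography}

\end{document}
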